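\documentclass{amsart}

\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{pro}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\newcommand{\Cset}{\mathbb{C}}
\newcommand{\Rset}{\mathbb{R}}
\newcommand{\Tset}{\mathbb{T}}
\newcommand{\Zset}{\mathbb{Z}}
\newcommand{\rmd}{{\rm d}}
\newcommand{\rme}{{\rm e}}
\newcommand{\rmi}{{\rm i}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\DeclareMathOperator{\Order}{O}
\DeclareMathOperator{\am}{am}
\DeclareMathOperator{\cn}{cn}
\DeclareMathOperator{\dn}{dn}
\DeclareMathOperator{\sn}{sn}
\DeclareMathOperator{\osc}{osc}
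\DeclareMathOperator{\diag}{diag}

\begin{document}

\title{The local Birkhoff conjecture for billiards in normed planes}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
The Euclidean billiard inside an ellipse has an invariant curve of periodic
points for every small rational rotation number.
We deform both a noncircular ellipse and the norm of the plane.
We prove that these curves survive only when the table is still an ellipse and
the norm is still Euclidean, up to adding a linear form.
The linearized statement is false: it fails in exactly two directions,
and these are obstructed at second order.
\end{abstract}

\maketitle

\section{Introduction}

Billiard trajectories are the inscribed polygonal lines of stationary length,
so every way of measuring lengths in the plane has its own reflection law.
Let $Q$ be an \emph{oval}; that is, an oriented simple closed curve of positive
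curvature.
Let $N$ be a \emph{Minkowski norm}; that is, a positively homogeneous function
of degree one, positive away from the origin, such that $\{N=1\}$ is an oval.
We do not ask that $N(-\xi)=N(\xi)$.
The trajectories of the \emph{Minkowski billiard} $(Q,N)$ are the sequences
$q_j \in Q$ that are critical for $\sum_j N(q_{j+1}-q_j)$.
E.~Gutkin and S.~Tabachnikov~\cite{GT} developed the theory of these billiards.
See~\cite{BMsurvey} for a recent survey.

Let $\gamma$ be a $2\pi$-periodic parameterization of $Q$.
A \emph{resonant curve} of rotation number $m/n \in (0,1)$ is the graph of an
increasing homeomorphism $G:\Rset \to \Rset$ such that
$G(\varphi+2\pi)=G(\varphi)+2\pi$, $G^n(\varphi)=\varphi+2\pi m$, and
$\big(\gamma(G^j(\varphi))\big)_{j \in \Zset}$ is a trajectory for all $\varphi$.
We say that $(Q,N)$ is \emph{$\rho_0$-integrable} when it has a resonant curve
for each rational number in $(0,\rho_0)$.
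This is the notion of integrability near the boundary used in~\cite{HKS,Koval}.
It holds whenever the phase space is continuously foliated by invariant graphs
from the boundary up to the rotation number $\rho_0$.

The Euclidean billiard inside an ellipse is $1/2$-integrable.
Linear changes of coordinates map trajectories to trajectories,
and adding a linear form to the norm does not change them.
Thus, $(Q,N)$ is $1/2$-integrable if $Q$ is an ellipse and
\[
N(\xi) = \sqrt{\langle A\xi,\xi\rangle} + \langle l,\xi\rangle
\]
for some positive definite matrix $A$ and some vector $l$.
We call such pairs \emph{elliptic}.
They depend on ten parameters.
The Birkhoff conjecture~\cite{Poritsky} claims that ellipses are the only
integrable Euclidean tables.
Its version for normed planes claims that elliptic pairs are the only
integrable Minkowski billiards.

Much is known when the norm is Euclidean.
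M.~Bialy~\cite{Bialy} solved the case of a completely foliated phase space,
and M.~Bialy and A.~Mironov~\cite{BM} the case of centrally symmetric tables
foliated up to the rotation number $1/4$.
A.~Avila, J.~De Simoi, and V.~Kaloshin~\cite{ADK} proved a local version near
ellipses of small eccentricity, which V.~Kaloshin and A.~Sorrentino~\cite{KS}
extended to all ellipses.
The local problem for $\rho_0$-integrable tables was studied in~\cite{HKS} and
solved by I.~Koval~\cite{Koval} outside a locally finite set of eccentricities.
G.~Huang~\cite{Huang} has recently considered arbitrary intervals of rotation
numbers near noncircular ellipses.
Finally, two preprints of OpenAI~\cite{OA1,OA2} give a global proof for smooth
tables foliated near the boundary.

In all these works the reflection law is fixed and there is a single unknown
function.
They leave open whether a change of the norm can restore the invariant curves
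destroyed by a change of the table.
As far as we know, this was open even for small changes.
We settle the local problem near every noncircular ellipse.

\begin{theorem}\label{thm:Main}
Let $Q_0$ be a noncircular ellipse and let $\rho_0 \in (0,1/2)$.
There exists $\epsilon_0>0$ with the following property.
If $Q$ is $\epsilon_0$-close to $Q_0$ in the $C^{22}$-norm,
$N$ is $\epsilon_0$-close to the Euclidean norm in the $C^{22}$-norm on the
unit circle, and $(Q,N)$ is $\rho_0$-integrable, then $(Q,N)$ is an elliptic pair.
In particular, if $N$ is symmetric, then it comes from a scalar product.
\end{theorem}

The local Euclidean results in~\cite{ADK,KS,HKS,Koval} rest on the fact that
the linearized problem has only the obvious solutions.
This is no longer true when the norm varies.

\begin{theorem}\label{thm:Linear}
The first order deformations of $Q_0$ and the Euclidean norm whose
Melnikov potentials are constant at all small rational rotation numbers
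form a space of dimension twelve.
The ones tangent to elliptic pairs form a subspace of dimension ten.
\end{theorem}

Our argument has three parts.
First, we attach a first order and a second order Melnikov potential to each
resonance.
Second, we turn the conditions at the rotation numbers $1/n$ and $2/n$
into a Volterra integral equation, which continues any admissible deformation
analytically along every path that avoids four complex points per period.
Third, we study the potentials near those points.
The singularities of the table and the norm can cancel each other at first
order, which produces two logarithmic deformations.
At second order a squared logarithm appears, and a positivity argument shows
that nothing can cancel it.

The study of Melnikov potentials of elliptic billiards through their complex
singularities is due to A.~Delshams and R.~Ram\'{\i}rez-Ros~\cite{DR} for
separatrices and to S.~Pinto-de-Carvalho and R.~Ram\'{\i}rez-Ros~\cite{PR} for
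resonant caustics.
J.~Damasceno, M.~J.~Dias Carneiro, and R.~Ram\'{\i}rez-Ros~\cite{DDR} located
the pairs of singular points, one bounce apart, that we use,
and determined which terms of the potential are singular there.
Analytic continuation of the deformation also plays a role in~\cite{KS}.
The passage from Fourier conditions to a nonlinear statement,
by truncation and interpolation, goes back to~\cite{ADK}.

Our result is local, and our proof needs $Q_0$ to be noncircular.
We make no claim about neighborhoods of the circle or about the global problem.

The paper is arranged as follows.
Section~\ref{sec:Ellipse} collects formulas for the unperturbed billiard.
We describe and normalize the deformations in Section~\ref{sec:Deformations}.
The Melnikov potentials are introduced in Section~\ref{sec:Melnikov},
and the analytic continuation is obtained in Section~\ref{sec:Continuation}.
In Section~\ref{sec:Singularities} we analyze the singularities and
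prove both theorems.

\section{The Euclidean billiard inside an ellipse}\label{sec:Ellipse}

Let $0<b<a$, $c=\sqrt{a^2-b^2}$, $B=\diag(a,b)$, and
$e(\varphi)=(\sin\varphi,\cos\varphi)$.
After an isometry, the oriented ellipse $Q_0$ is parameterized by
$\gamma_0(\varphi)=Be(\varphi)$. Set
\[
D(\varphi)=|\gamma_0'(\varphi)|^2=a^2\cos^2\varphi+b^2\sin^2\varphi .
\]
The zeros of $D$ are simple.
They are the points of $\varphi_*+\pi\Zset$ and their conjugates, where
\[
\Re\varphi_*=\pi/2,\qquad \Im\varphi_*>0,\qquad
\sin\varphi_*=a/c,\qquad \cos\varphi_*=-\rmi b/c .
\]
Let $X$ be the primitive of $ab/D$ that vanishes at zero.
Then $Be(X(\varphi))$ is a positive multiple of $e(\varphi)$,
and $\vartheta(\varphi)=X(\varphi)-\varphi$ is $\pi$-periodic on $\Rset$.

We use the notation of~\cite[Chapters 21 and 22]{WW} for elliptic functions.
Given $\lambda\in(0,b)$, we define the modulus $k$, with complete integrals
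$K$ and $K'$, and the quantities $\eta\in(0,K)$, $\omega$, and $\tau$ by
\[
k^2=\frac{c^2}{a^2-\lambda^2},\qquad \sn\eta=\frac{\lambda}{b},\qquad
\omega=\frac{\pi\eta}{K},\qquad \tau=\frac{\pi K'}{2K}.
\]
Near $\lambda=0$, $\omega$ is an odd analytic function of $\lambda$ with
positive derivative, so we take it as the parameter.
We fix $0<\omega_0<\min\{\pi/4,2\pi\rho_0\}$ so small that all these
quantities are holomorphic in $|\omega|<2\omega_0$.
We note that $\lambda$ and $\eta$ are odd in $\omega$,
whereas $k$, $K$, and $\tau$ are even.
The semi-axes will later vary in a small neighborhood of their initial values.
The number $\omega_0$ and the positive constants $C$ and $c_0$,
which may change from line to line, are uniform in that neighborhood.

Let $\Phi(x,\omega)=\am(2Kx/\pi,k)$.
This function is even in $\omega$, and $\Phi(x+\pi,\omega)=\Phi(x,\omega)+\pi$.
Whenever $(x,\omega)$ are the variables, we write
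\[
t=2Kx/\pi,\qquad \varphi=\Phi(x,\omega),\qquad
\psi=\Phi(x+\omega/2+\pi/2,\omega).
\]
A subscript $\pm$ means that $x$ is replaced by $x\pm\omega$,
and $\Delta V=V_+-V$.

The next lemma contains the parameterization of the trajectories
in~\cite{CF} and the symmetry between impact points and velocities
found by A.~Veselov~\cite{Veselov}.

\begin{lemma}\label{lem:Chords}
Let $\ell=2ab\lambda/D(\psi)$. Then
\begin{equation}\label{eq:Chords}
\gamma_0(\varphi_+)-\gamma_0(\varphi)=\ell\, e(\psi),\qquad
B\big(e(\psi_-)-e(\psi)\big)=\frac{2ab\lambda}{D(\varphi)}\,e(\varphi).
\end{equation}
The points $\gamma_0(\Phi(x+j\omega,\omega))$, $j\in\Zset$, form a Euclidean
billiard trajectory.
The sine of its angle with $Q_0$ at $\gamma_0(\varphi)$ is
$\lambda/\sqrt{D(\varphi)}$.
\end{lemma}

\begin{proof}
Let $k'=\sqrt{1-k^2}$ and $E=1-k^2\sn^2\eta\sn^2t$.
We have $b\dn\eta=ak'$ and $e(\am(t+K))=(\cn t,-k'\sn t)/\dn t$. Hence,
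\begin{equation}\label{eq:DShifted}
D(\am(t+K))=b^2E/\dn^2t .
\end{equation}
The addition formulas give
\[
\gamma_0(\am(t+\eta))-\gamma_0(\am(t-\eta))
=2a\sn\eta\dn t\,(\cn t,-k'\sn t)/E .
\]
Replacing $t$ by $t+\eta$, we obtain the first identity.
The second one is the first one at the point $x-\omega/2+\pi/2$.
It says that $e(\psi_-)-e(\psi)$ is normal to $Q_0$ and has length
$2\lambda/\sqrt{D(\varphi)}$, which proves the remaining claims.
\end{proof}

The Jacobi theta function $\Theta$ is entire, $2K$-periodic, positive on
$\Rset$, and has simple zeros exactly at $\rmi K'+2K\Zset+2\rmi K'\Zset$.
It satisfies
\[
\dn t=\sqrt{k'}\,\frac{\Theta(t+K)}{\Theta(t)},\qquad
1-k^2\sn^2\eta\sn^2t=
\frac{\Theta(0)^2\Theta(t+\eta)\Theta(t-\eta)}{\Theta(\eta)^2\Theta(t)^2}.
\]
Therefore, (\ref{eq:DShifted}) can be written as
\begin{equation}\label{eq:DTheta}
D(\am t)=D_0\,\frac{\Theta(t+K+\eta)\Theta(t+K-\eta)}{\Theta(t)^2},\qquad
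D_0=\frac{b^2\Theta(0)^2}{k'\Theta(\eta)^2}.
\end{equation}

\begin{lemma}\label{lem:Telescoping}
Let $\alpha,\beta\in\Rset$ and $g=\alpha\log D+\beta\vartheta$. Then
\[
g(\varphi)+g(\psi)=\Delta V+2\alpha\log D_0,\qquad
V=\alpha\log\frac{\Theta(t)}{\Theta(t+K-\eta)}+\beta\,\frac{\varphi-\psi_-}{2}.
\]
The function $V$ is real analytic in $(x,\omega)$ and $\pi$-periodic in $x$.
\end{lemma}

\begin{proof}
The case $g=\log D$ follows by multiplying the identities~(\ref{eq:DTheta})
at $t$ and $t+\eta+K$.
The chord $\gamma_0(\varphi_+)-\gamma_0(\varphi)$ is parallel to
$\gamma_0'((\varphi+\varphi_+)/2)$, so
\begin{equation}\label{eq:Midpoint}
X(\psi)=(\varphi+\varphi_++\pi)/2 .
\end{equation}
At the point $x-\omega/2+\pi/2$ this reads $X(\varphi)=(\psi_-+\psi-\pi)/2$.
Adding both relations gives the case $g=\vartheta$.
\end{proof}

We also need the complex zeros of $D\circ\Phi$,
which were located in~\cite{DDR}.

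\begin{lemma}\label{lem:Exceptional}
Let $0<\omega<\omega_0$ and $x_*=x_*(\omega)=\pi/2-\omega/2+\rmi\tau$.
The function $\Phi(\cdot,\omega)$ is holomorphic and $D\circ\Phi\neq0$ in the
strip $|\Im x|<\tau$.
The same holds at every point of the line $\Im x=\tau$,
but for the following \emph{exceptional points}:
\begin{enumerate}
\item
The points of $\rmi\tau+\pi\Zset$, which are simple zeros of $\rme^{\rmi\Phi}$;
\item
The points of $\{x_*,x_*+\omega\}+\pi\Zset$,
which are simple zeros of $D\circ\Phi$.
\end{enumerate}
Besides, $\Phi(x_*,\omega)=\varphi_*$ and
$\Phi(x_*+\omega+s,\omega)=\Phi(x_*-s,\omega)$ for small $s$.
\end{lemma}

\begin{proof}
The list follows from~(\ref{eq:DTheta}) and the fact that
$\rme^{-\rmi\am t}=\cn t-\rmi\sn t$ has simple poles at $\rmi K'+2K\Zset$.
The amplitude maps the rectangle $0<\Re t<K$, $0<\Im t<K'$ onto the
half-strip $0<\Re\varphi<\pi/2$, $\Im\varphi>0$,
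and $\varphi_*$ is the only zero of $D$ in its closure.
The last identity holds because $\dn$ is odd about $K+\rmi K'$.
\end{proof}

\section{Deformations of the table and the norm}\label{sec:Deformations}

Let $\Tset=\Rset/2\pi\Zset$.
A \emph{deformation} is a pair $w=(u,v)$ of real functions on $\Tset$.
If it is $C^2$-small, then it defines the Minkowski billiard
\[
\gamma_u(\varphi)=(1+u(\varphi))\gamma_0(\varphi),\qquad
N_v(e(\psi))=1+v(\psi).
\]
Every pair close to $(Q_0,|\cdot|)$ has this form. We always write
\[
\mu=u/D,\qquad \nu=v/D .
\]
Let $\cE$ be the ten-dimensional space of pairs of trigonometric polynomials
of degree at most two. Let
\[
\cZ=\big\{(Dg,Dg): g=\alpha\log D+\beta\vartheta,\ \alpha,\beta\in\Rset\big\}
\]
be the space of \emph{logarithmic deformations}.
The function $g'=(\alpha D'+\beta ab)/D-\beta$ is rational in
$\rme^{2\rmi\varphi}$, and $D'(\varphi_*)=2\rmi ab$. Hence,
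\begin{equation}\label{eq:Residue}
r:=\operatorname{Res}_{\varphi_*}g'=\alpha-\rmi\beta/2,\qquad
g'(\rmi\infty)=-2\rmi r .
\end{equation}
In particular, $g$ is branched at $\varphi_*$ unless $\alpha=\beta=0$,
so $\cK=\cE\oplus\cZ$ has dimension twelve.
We denote by $\cK^\perp$ its orthogonal complement in $L^2(\Tset,\Rset^2)$.

Given a matrix $M\in{\rm GL}_2(\Rset)$ and small vectors $q,l\in\Rset^2$,
we say that the pair $(M^{-1}Q+q,\,N\circ M+\langle l,\cdot\rangle)$ is
\emph{equivalent} to $(Q,N)$.
Equivalence preserves both ellipticity and $\rho_0$-integrability.

\begin{lemma}\label{lem:Normalization}
Every pair $(Q,N)$ that is $C^{22}$-close to $(Q_0,|\cdot|)$ is equivalent to
the pair defined by a deformation $w\in\cZ\oplus\cK^\perp$ of an ellipse with
semi-axes $(\tilde a,\tilde b)$.
Here, $\cZ$ and $\cK$ refer to this new ellipse.
Besides, $(\tilde a,\tilde b)\to(a,b)$ and $\|w\|_{C^{22}}\to0$
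as $(Q,N)\to(Q_0,|\cdot|)$.
The tangent space to the family of elliptic pairs at $(Q_0,|\cdot|)$ is $\cE$.
\end{lemma}

\begin{proof}
Let $\mathfrak p=(M,q,l,\tilde a,\tilde b)$ be close to
$\mathfrak p_0=({\rm Id},0,0,a,b)$.
Let $w(\mathfrak p)$ be the deformation of the ellipse with semi-axes
$(\tilde a,\tilde b)$ that defines the equivalent pair given by $(M,q,l)$.
If $(Q,N)=(Q_0,|\cdot|)$, then $w(\mathfrak p_0)=0$ and the differential of
$w$ at $\mathfrak p_0$ is
\[
\dot u=\big\langle e,B^{-1}\dot q-B^{-1}(\dot MB+\dot B)e\big\rangle,\qquad
\dot v=\big\langle e,\dot Me+\dot l\,\big\rangle ,
\]
where $\dot B$ is diagonal. It takes values in $\cE$.
If it vanishes, then $\dot l=\dot q=0$ and $\dot M$ is antisymmetric.
The symmetric part of $B^{-1}\dot MB$ is then off-diagonal,
and it is nonzero unless $\dot M=0$, because $a\neq b$.
So $\dot M=\dot B=0$, and the differential is an isomorphism onto $\cE$.

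Let $\Pi$ be the projection onto $\cE$ along $\cZ\oplus\cK^\perp$,
which depends smoothly on $(\tilde a,\tilde b)$.
The map $\mathfrak p\mapsto\Pi w(\mathfrak p)$ and its differential depend
continuously on $(Q,N)$.
The implicit function theorem gives a zero $\mathfrak p$ that tends to
$\mathfrak p_0$.
This proves the first two claims.
Finally, the first order variation of $u$ among ellipses is an arbitrary sum
of a quadratic form and a linear form in $e$,
and so is the variation of $v$ among the norms of elliptic pairs.
\end{proof}

Next, we expand the generating function.
We write
$\gamma_u(\varphi')-\gamma_u(\varphi)=
\sin\frac{\varphi'-\varphi}{2}\,\Gamma_u(\varphi,\varphi')$.
The map $\Gamma_u$ is symmetric and affine in $u$,
the map $\Gamma_0=2\gamma_0'((\varphi+\varphi')/2)$ never vanishes,
and $\|\Gamma_u-\Gamma_0\|_{C^2(\Rset^2)}\le C\|u\|_{C^3}$.
Thus, the function
\[
S^w(\varphi,\varphi')=
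\sin\tfrac{\varphi'-\varphi}{2}\,N_v(\Gamma_u(\varphi,\varphi'))
\]
is defined on $\Rset^2$, it is antisymmetric,
and it is the length of the chord if $0\le\varphi'-\varphi\le2\pi$.
It has the \emph{twist property} $\partial_1\partial_2S^w>0$ for
$0<\varphi'-\varphi<2\pi$.
Indeed, the Hessian of $N_v$ is a positive multiple of the square of the
component normal to the chord, and these components have opposite signs for
the tangent vectors at the two ends. In the unperturbed case,
\begin{equation}\label{eq:Twist}
\partial_1\partial_2S^0(\varphi,\varphi')=
\tfrac12a^2b^2D\big(\tfrac{\varphi+\varphi'}{2}\big)^{-3/2}
\sin\tfrac{\varphi'-\varphi}{2}.
\end{equation}

Let $\ell=S^0(\varphi,\varphi')$ and $e(\psi)=\Gamma_0/|\Gamma_0|$,
in agreement with Lemma~\ref{lem:Chords}.
Let $d_\parallel$ and $d_\perp$ be the components of
$u(\varphi')\gamma_0(\varphi')-u(\varphi)\gamma_0(\varphi)$
along $e(\psi)$ and $e'(\psi)$.
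The terms of $S^w$ that are linear and quadratic in $w$ are
\begin{equation}\label{eq:S1S2}
S_1=d_\parallel+\ell v(\psi),\qquad
S_2=\frac{d_\perp^2}{2\ell}+d_\parallel v(\psi)+d_\perp v'(\psi).
\end{equation}
If $\epsilon=\|w\|_{C^3}$ is small, then Taylor's formula gives
\begin{equation}\label{eq:Taylor}
\begin{gathered}
\|S^w-S^0\|_{C^2}\le C\epsilon,\qquad
\|S^w-S^0-S_1\|_{C^1}\le C\epsilon^2,\\
\|S^w-S^0-S_1-S_2\|_{C^0}\le C\epsilon^3 .
\end{gathered}
\end{equation}

\section{First and second order Melnikov potentials}\label{sec:Melnikov}

We begin with a standard fact about twist maps.

\begin{lemma}\label{lem:Calibration}
Let $G$ define a resonant curve of rotation number $m/n$ for $S=S^w$.
There exists a function $P$ with $2\pi$-periodic derivative such that,
for $0\le\varphi'-\varphi\le2\pi$,
\begin{equation}\label{eq:Calibration}
S(\varphi,\varphi')=P(\varphi')-P(\varphi)+\mbox{\rm constant}-
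\int_{G(\varphi)}^{\varphi'}\!\int_\varphi^{G^{-1}(y')}
\partial_1\partial_2S(y,y')\,\rmd y\,\rmd y' .
\end{equation}
The maximum of $\sum_{j=0}^{n-1}S(\varphi_j,\varphi_{j+1})$ under the
constraints $\varphi_0=\varphi$, $\varphi_n=\varphi+2\pi m$, and
$0\le\varphi_{j+1}-\varphi_j\le2\pi$ does not depend on $\varphi$.
\end{lemma}

\begin{proof}
Let $P'(\varphi)=-\partial_1S(\varphi,G(\varphi))=
\partial_2S(G^{-1}(\varphi),\varphi)$.
The gradient of $S(\varphi,\varphi')-P(\varphi')+P(\varphi)$ vanishes on the
graph of $G$, which is rectifiable, so this function is constant there.
We obtain~(\ref{eq:Calibration}) by integrating its derivative in $\varphi'$.
The double integral is nonnegative and vanishes on the graph.
Hence, the maximum is $P(\varphi+2\pi m)-P(\varphi)$ plus a constant.
\end{proof}

A \emph{resonance} is a pair $(m,n)$ of positive integers,
not necessarily relatively prime, such that $\omega=2\pi m/n<\omega_0$.
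We set $x_j=x+j\omega$.
A tilde denotes the change to the variable $x$; for instance,
$\tilde S_1(x,x')=S_1(\Phi(x,\omega),\Phi(x',\omega))$.
In arc-length parameters, the mixed derivative of a Euclidean chord length is
the product of the sines of the two angles divided by the length.
So Lemma~\ref{lem:Chords} gives
\begin{equation}\label{eq:J}
J(x,\omega):=\partial_1\partial_2\tilde S^0(x,x+\omega)=
\Phi_x(x,\omega)\Phi_x(x+\omega,\omega)\,\lambda D(\psi)/2ab .
\end{equation}

\begin{definition}
The \emph{first and second order Melnikov potentials} of a deformation $w$ at
the resonance $(m,n)$ are
\[
L_1[w](x)=\sum_{j=0}^{n-1}\tilde S_1(x_j,x_{j+1}),\qquad
L_2[w](x)=\sum_{j=0}^{n-1}\tilde S_2(x_j,x_{j+1})+\max_h I(h),
\]
where $h=(h_0,\dots,h_n)\in\Rset^{n+1}$ satisfies $h_0=h_n=0$, and
\[
I(h)=\sum_{j=0}^{n-1}\Big(
(h_j\partial_1+h_{j+1}\partial_2)\tilde S_1(x_j,x_{j+1})
-\tfrac12J(x_j,\omega)(h_{j+1}-h_j)^2\Big).
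\]
\end{definition}

\begin{pro}\label{pro:Potentials}
The Melnikov potentials have the following properties:
\begin{enumerate}
\item
The first one is defined for all $w\in L^2$ by the formula
\[
L_1[w](x)=2ab\lambda\sum_{j=0}^{n-1}
\Big(\mu\big(\Phi(x_j,\omega)\big)+
\nu\big(\Phi(x_j+\omega/2+\pi/2,\omega)\big)\Big);
\]
\item
The second one is a quadratic form in $w$,
and $|L_2[w]|\le Cn^4\|w\|_{C^3}^2$;
\item
If $n^4\|w\|_{C^3}\le c_0$ and the billiard defined by $w$ has a resonant curve
of rotation number $m/n$, then
$\osc\big(L_1[w]+L_2[w]\big)\le Cn^{10}\|w\|_{C^3}^3$.
\end{enumerate}
\end{pro}

\begin{proof}
We deduce from~(\ref{eq:Chords}) and~(\ref{eq:S1S2}) that
\begin{equation}\label{eq:S1Orbit}
\tilde S_1(x,x+\omega)=
\Delta\big(u(\varphi)\langle e(\psi_-),\gamma_0(\varphi)\rangle\big)
+2ab\lambda\big(\mu(\varphi)+\nu(\psi)\big),
\end{equation}
which proves the first claim.

Let $\epsilon=\|w\|_{C^3}$ and $|h|^2=\sum_j(h_{j+1}-h_j)^2$,
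so that $|h_j|\le n^{1/2}|h|$.
The linear part of $I$ is bounded by $C\epsilon n^{3/2}|h|$, and $J\ge c_0/n$.
Hence, $0\le\max I\le Cn^4\epsilon^2$.
The maximizer is linear in $w$ and satisfies
\begin{equation}\label{eq:SizeH}
|h|\le Cn^{5/2}\epsilon,\qquad \max_j|h_j|\le Cn^3\epsilon .
\end{equation}
This proves the second claim.

Let $W^w(h)=\sum_j\tilde S^w(x_j+h_j,x_{j+1}+h_{j+1})$.
We call $h$ feasible when all the steps $\omega+h_{j+1}-h_j$ belong to
$[0,2\pi]$.
By Lemma~\ref{lem:Calibration}, neither $W^0(0)$ nor the maximum of $W^w$ over
feasible $h$ depends on $x$.
We apply~(\ref{eq:Calibration}) to $\tilde S^0$ and $G(x)=x+\omega$.
By~(\ref{eq:Twist}), the double integral for a step $d\in[0,2\pi]$ is at least
\[
c_0\int_\omega^d(d-s)\sin(s/2)\,\rmd s\ge
\frac{c_0}{3}\sin(\omega/2)(d-\omega)^2 .
\]
Here, we have used that $\sin(s/2)$ is concave and nonnegative on $[0,2\pi]$.
Thus, $W^0(h)\le W^0(0)-c_0|h|^2/n$ for feasible $h$.
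Since $\tilde S^w-\tilde S^0$ is $C\epsilon$-Lipschitz,
any feasible maximizer of $W^w$ also satisfies~(\ref{eq:SizeH}).
Conversely, any $h$ that satisfies~(\ref{eq:SizeH}) is feasible when
$n^4\epsilon$ is small.
For all such $h$, (\ref{eq:Taylor}) and~(\ref{eq:Calibration}) give
\[
W^w(h)=W^0(0)+\sum_{j=0}^{n-1}(\tilde S_1+\tilde S_2)(x_j,x_{j+1})
+I(h)+\Order(n^{10}\epsilon^3).
\]
The third claim follows by taking maxima.
\end{proof}

We need a more explicit formula for $L_2$ on logarithmic deformations.
Let $\tau_0$ be the value of $\tau$ at $\omega=0$, and
\[
\Lambda=\rmi\tau_0+\tfrac{\pi}{2}\Zset+2\rmi\tau_0\Zset .
\]
This set consists of the zeros and poles of $\dn t$ when $\omega=0$.
We say that a function of $(x,\omega)$ is \emph{tame} when it is meromorphic on
$\Cset\times\{|\omega|<\omega_0\}$, real analytic and real valued for real
$(x,\omega)$, and holomorphic at each point $(x,0)$ with $x\notin\Lambda$.

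\begin{pro}\label{pro:Logarithmic}
Let $z=(u,v)=(Dg,Dg)\in\cZ$.
There exists a function $F(x,\omega)$ such that, at every resonance,
\[
L_1[z]=\mbox{\rm constant},\qquad
L_2[z](x)=\sum_{j=0}^{n-1}F(x_j,\omega)+\mbox{\rm constant}.
\]
It has the following properties:
\begin{enumerate}
\item
It can be written as
\begin{equation}\label{eq:F}
F=\frac{d_\perp^2}{2\ell}+d_\parallel v(\psi)+d_\perp v'(\psi)+\frac{p^2}{2J},
\end{equation}
where $d_\parallel$, $d_\perp$, $v(\psi)$, $v'(\psi)$, and $p$ are affine
functions of $g(\varphi)$, $g(\varphi_+)$, and $g(\psi)$ with tame
coefficients, and both $\lambda/\ell$ and $\lambda/J$ are tame;
\item
The product $\lambda F$ is real analytic in $(x,\omega,a,b)$,
$2\pi$-periodic in $x$, and quadratic in $z$;
\item
$F(x+\omega,-\omega)=-F(x,\omega)$.
\end{enumerate}
\end{pro}

\begin{proof}
Let $U=u(\varphi)\langle e(\psi_-),\gamma_0(\varphi)\rangle+2ab\lambda V$,
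with $V$ as in Lemma~\ref{lem:Telescoping}.
Then~(\ref{eq:S1Orbit}) becomes
\begin{equation}\label{eq:Coboundary}
\tilde S_1(x,x+\omega)=\Delta U+c_1(\omega),
\end{equation}
so $L_1[z]$ is constant.
By analyticity, (\ref{eq:Coboundary}) also holds for $\omega\le0$.
Its derivative in $x$ allows us to define
\begin{equation}\label{eq:p}
p=\partial_2\tilde S_1(x,x+\omega)-U_x(x+\omega,\omega)
=-\partial_1\tilde S_1(x,x+\omega)-U_x(x,\omega).
\end{equation}
We define $F$ by~(\ref{eq:F}).
Let $p_j$ and $J_j$ be the values of $p$ and $J$ at $x_j$.
The linear part of $I(h)$ is $\sum_jp_j(h_{j+1}-h_j)$,
and the only constraint on these differences is that they add up to zero.
Therefore,
\[
2\max_hI(h)=\sum_j\frac{p_j^2}{J_j}
-\Big(\sum_j\frac{p_j}{J_j}\Big)^2\Big(\sum_j\frac1{J_j}\Big)^{-1}.
\]

Let us check that the last two sums do not depend on $x$.
Set $\kappa=\Phi_\omega/\Phi_x$.
Differentiating the trajectories $\Phi(x+j\omega,\omega)$ in $\omega$,
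we see that $h_j=j+\kappa(x_j,\omega)$ solves the linearized billiard equation
$J_j(h_{j+1}-h_j)=J_{j-1}(h_j-h_{j-1})$.
So $J(1+\Delta\kappa)$ has the periods $\omega$ and $2\pi$ in $x$.
It is constant in $x$ if $\omega/2\pi$ is irrational,
and then for all $\omega$ by continuity.
This constant $c_2(\omega)$ is nonzero for $\omega>0$,
since $1+\Delta\kappa$ has average one.
On the other hand, the derivative of~(\ref{eq:Coboundary}) in $\omega$ is
\[
p\,(1+\Delta\kappa)=\Delta(U_\omega-\kappa U_x)+c_1'(\omega).
\]
Hence, $\sum_j1/J_j=n/c_2$ and $\sum_jp_j/J_j=nc_1'/c_2$.
This proves the formula for $L_2[z]$.

The components of $e(\varphi)$, $e(\varphi_+)$, and $e(\psi)$ are tame,
and so are $\Phi_x^{\pm1}$, $1/D(\psi)$, $V_x$, and their shifts by $\omega$.
Besides, $u'=v'=D'g+Dg'$, where $Dg'$ is a trigonometric polynomial.
The derivatives of $\ell$ and $\psi$ with respect to the second endpoint of the
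chord are $\langle\gamma_0'(\varphi_+),e(\psi)\rangle$ and $D(\psi)/2ab$;
see~(\ref{eq:Midpoint}).
The first two properties follow from these facts and
formulas~(\ref{eq:S1S2}), (\ref{eq:J}), and~(\ref{eq:p}).

Finally, we compare~(\ref{eq:Coboundary}) at $(x,\omega)$ and at
$(x+\omega,-\omega)$.
Since $S_1$ is antisymmetric, $U_x(x,\omega)-U_x(x,-\omega)$ has the periods
$\omega$ and $2\pi$.
It has zero average, so it vanishes by the argument above.
Then~(\ref{eq:p}) gives $p(x+\omega,-\omega)=p(x,\omega)$,
whereas $\tilde S_2(x,x+\omega)$ and $J$ change sign under this substitution.
\end{proof}

\begin{remark}
Lemmas~\ref{lem:Chords} and~\ref{lem:Telescoping} are valid for all
$\lambda\in(0,b)$.
Thus, the logarithmic deformations have constant first order potentials at all
rational rotation numbers in $(0,1/2)$, not only near the boundary.
\end{remark}

\section{Analytic continuation of the deformations}\label{sec:Continuation}

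If the deformations $\epsilon z+\epsilon^2w+\Order(\epsilon^3)$ were
integrable, then $(w,z)$ would satisfy the following condition.

\begin{definition}
A pair $(w,z)\in L^2(\Tset,\Rset^2)\times\cZ$ is \emph{balanced} when
$L_1[w]+L_2[z]$ is constant almost everywhere at every resonance.
\end{definition}

Let $\cY$ be the universal cover of $\Cset\setminus\Lambda$,
with a fixed lift of the strip $|\Im y|<\tau_0$.
A \emph{symbol} is a function of $(y,s)$ that is holomorphic near
$\cY\times\{\infty\}$ in $\cY\times(\Cset\cup\{\infty\})$
and $2\pi$-periodic for real $y$.
We associate to each deformation $w$ the vector function
\begin{equation}\label{eq:f}
f(y)=\big(\mu(\Phi(y,0)),\ \nu(\Phi(y+\pi/2,0))\big),
\end{equation}
whose Fourier coefficients are denoted by $\hat f(n)$.

Let $n\in\Zset$ with $|n|$ large.
For $m=1,2$, we take the $n$-th Fourier coefficient of $L_1[w]/(2ab\lambda|n|)$
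at the resonance $(m,|n|)$.
These two numbers form a vector $A_n[w]\in\Cset^2$.
We define $A_n^{(2)}[z]$ in the same way from $L_2[z]$.
We note that $c_0\le\lambda|n|\le C$ at these resonances.

\begin{lemma}\label{lem:Rows}
There exists a matrix symbol $\mathbf W$, with
$\mathbf W(y,\infty)=
\left(\begin{smallmatrix}1&-1\\1&1\end{smallmatrix}\right)$,
and, for each $z\in\cZ$, a vector symbol $\mathbf b$, such that
\[
A_n[w]=\frac1{2\pi}\int_0^{2\pi}\mathbf W(y,n)f(y)\rme^{-\rmi ny}\rmd y,\qquad
A_n^{(2)}[z]=\frac{n^2}{2\pi}\int_0^{2\pi}\mathbf b(y,n)\rme^{-\rmi ny}\rmd y .
\]
Besides, for all large $|n|$,
\begin{equation}\label{eq:Rows}
|\hat f(n)|\le C\big|A_n[w]+A_n^{(2)}[z]\big|
+C\big(\|w\|_{L^2}+\|z\|_{L^2}^2\big)/|n| .
\end{equation}
\end{lemma}

\begin{proof}
We define $\xi(y,\omega)$ by $\Phi(\xi,\omega)=\Phi(y,0)$.
If $k_0$ and $K_0$ are the values of $k$ and $K$ at $\omega=0$,
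then $\xi(0,\omega)=0$ and
\[
\xi_y=\frac{K_0}{K}\left(1-(k^2-k_0^2)
\frac{\sn^2(2K_0y/\pi,k_0)}{\dn^2(2K_0y/\pi,k_0)}\right)^{-1/2}.
\]
Hence, $\xi-y$ is holomorphic near $\cY\times\{0\}$, $\pi$-periodic for real
$y$, even in $\omega$, and $\Order(\omega^2)$. It follows that
\[
W_m(y,s)=\xi_y(y,2\pi m/s)\exp\big(-\rmi s(\xi(y,2\pi m/s)-y)\big)
\]
is a symbol with $W_m(y,\infty)=1$.
So is $W_m(y+\pi/2,s)$, because $\Lambda+\pi/2=\Lambda$.
All the $n$-th Fourier coefficients of the $|n|$ summands in
Proposition~\ref{pro:Potentials}(1) are equal.
We substitute $x=\xi(y,\omega)$ in the term with $\mu$,
and $x+\omega/2+\pi/2=\xi(y+\pi/2,\omega)$ in the term with $\nu$.
Since $\rme^{\rmi n\omega/2}=(-1)^m$, we obtain the first formula with
\[
\mathbf W(y,s)=
\begin{pmatrix}
W_1(y,s)&-W_1(y+\pi/2,s)\\
W_2(y,s)&W_2(y+\pi/2,s)
\end{pmatrix}.
\]

The $m$-th component of $A_n^{(2)}[z]$ is the $n$-th Fourier coefficient of
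$F/2ab\lambda$ at $\omega=2\pi m/|n|$.
By Proposition~\ref{pro:Logarithmic}(3), we can take $\omega=2\pi m/n$ instead.
By Proposition~\ref{pro:Logarithmic}(1), $\lambda F$ is holomorphic near
$\cY\times\{0\}$, since $\varphi$, $\varphi_+$, and $\psi$ are holomorphic and
avoid the zeros of $D$ there.
Thus, the second formula holds with the symbols
\[
\mathbf b_m(y,s)=
\frac{(\lambda F)(\xi(y,\omega),\omega)}{2ab\,(s\lambda)^2}\,W_m(y,s),
\qquad \omega=2\pi m/s .
\]

Finally, $A_n[w]=\mathbf W(\cdot,\infty)\hat f(n)+\Order(\|w\|_{L^2}/|n|)$.
Three integrations by parts in $x$ and Proposition~\ref{pro:Logarithmic}(2)
give $|A_n^{(2)}[z]|\le C\|z\|_{L^2}^2/|n|$.
These bounds imply~(\ref{eq:Rows}).
\end{proof}

The next lemma is a regularity statement of the kind known for elliptic
analytic pseudodifferential operators~\cite{BK}.
The convergence of our symbols at infinity gives a global conclusion.

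\begin{lemma}\label{lem:Volterra}
Let $\mathbf W$ be a matrix symbol such that $\mathbf W(y,\infty)$ is constant
and invertible, and let $\mathbf b$ be a vector symbol.
If $f\in L^2(\Tset,\Cset^2)$ satisfies
\[
\int_0^{2\pi}\big(\mathbf W(y,n)f(y)+n^2\mathbf b(y,n)\big)
\rme^{-\rmi ny}\rmd y=0
\]
for all large $|n|$, then $f$ extends to a holomorphic function on $\cY$.
\end{lemma}

\begin{proof}
We write $s^2\mathbf b=s^2b_0(y)+sb_1(y)+b_2(y,s)$, where $b_2$ is a symbol.
Integrating by parts, we can replace $s^2\mathbf b$ by the symbol
$\mathbf a=-b_0''-\rmi b_1'+b_2$.
We can also assume that $\mathbf W(y,\infty)={\rm Id}$.
Let $Y(y,s)=\mathbf W(y,s)f(y)+\mathbf a(y,s)$, and let
\[
T(x,s)=\sum_{n\in\Zset}\frac{\hat Y(n,s)}{s-n}\,\rme^{\rmi nx}
\]
be the periodic solution of $sT+\rmi T_x=Y$.
Since $\hat Y(n,n)=0$, the singularities at the large integers are removable.
So $s\mapsto T(\cdot,s)\in L^2$ is holomorphic for all large $|s|$.
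On circles of half-integer radius we have $\|T\|_{L^2}\le2\|Y\|_{L^2}\le C$.
By the maximum principle, $T$ is bounded, hence holomorphic, at $s=\infty$.
Looking at each Fourier coefficient, we find that
$T=Y(\cdot,\infty)/s+\Order(s^{-2})$.
Thus, on a large circle of half-integer radius,
\[
f(x)+\mathbf a(x,\infty)=\frac1{2\pi\rmi}\oint T(x,s)\,\rmd s .
\]
We insert here the formula
$T(x,s)=\rme^{\rmi sx}T(0,s)-\rmi\int_0^x\rme^{\rmi s(x-y)}Y(y,s)\rmd y$.
The result is the Volterra equation
\begin{equation}\label{eq:Volterra}
f(x)+\int_0^x\mathbf K(x,y)f(y)\,\rmd y=f_0(x),\qquad
\mathbf K(x,y)=\frac1{2\pi}\oint\rme^{\rmi s(x-y)}\mathbf W(y,s)\,\rmd s,
\end{equation}
where
\[
f_0(x)=-\mathbf a(x,\infty)
+\frac1{2\pi\rmi}\oint\rme^{\rmi sx}T(0,s)\,\rmd s
-\frac1{2\pi}\int_0^x\!\oint\rme^{\rmi s(x-y)}\mathbf a(y,s)\,\rmd s\,\rmd y .
\]
The circles in the integrals that contain symbols can be enlarged at will.
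Therefore, $\mathbf K$ is holomorphic on $\cY\times\cY$ and $f_0$ is
holomorphic on $\cY$.
We identify $\cY$ with the unit disk and integrate along radii.
On each smaller disk, the $j$-th term of the Neumann series
of~(\ref{eq:Volterra}) is bounded by $C^{j+1}/j!$.
So~(\ref{eq:Volterra}) has a holomorphic solution on $\cY$.
It agrees with $f$ on $\Rset$, because a Volterra equation has only one locally
integrable solution.
\end{proof}

\begin{pro}\label{pro:Continuation}
If $(w,z)$ is balanced, then $\mu$ and $\nu$ are real analytic and can be
continued along every path in $\Cset$ that starts on $\Rset$ and avoids the
zeros of $D$.
\end{pro}

\begin{proof}
The function~(\ref{eq:f}) extends to $\cY$ by the two previous lemmas.
The inverse of $\Phi(\cdot,0)$ is
$y=(\pi a/2K_0)\int_0^\varphi D^{-1/2}$,
which can be continued along any such path.
It avoids $\Lambda$, because $\sn(2K_0y/\pi,k_0)=\sin\varphi$ stays finite and
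different from $\pm1/k_0=\pm a/c$.
\end{proof}

\section{Computations near the complex singularities}\label{sec:Singularities}

Let $(w,z)$ be a balanced pair, with $z=(Dg,Dg)$. We consider the function
\[
H=H_1+H_2,\qquad
H_1=\mu(\varphi)+\mu(\varphi_+)+\nu(\psi),\qquad
H_2=\frac{F_-+F+F_+}{2ab\lambda}
\]
of the variables $(x,\omega)$.
We fix $\omega_1\in(0,\omega_0)$ and a small $r_0>0$, and set
\[
\cN=\big\{(x,\omega)\in\Cset^2:
|x-x_*(\omega)|<r_0,\ |\omega-\omega_1|<r_0\big\}.
\]
We continue each term of $H$ from the real domain to $\cN$ through the strip
$|\Im x|<\tau$.
By Lemma~\ref{lem:Exceptional} and Propositions~\ref{pro:Logarithmic}
and~\ref{pro:Continuation}, we obtain multivalued holomorphic functions on
$\cN\setminus\{x=x_*(\omega)\}$.
Let $\cM$ be the monodromy along a positive loop around $x=x_*(\omega)$.
During this loop, $\varphi$ and $\varphi_+$ turn once around $\varphi_*$,
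whereas $\psi$ increases by $2\pi$ and keeps a large imaginary part.

\begin{lemma}\label{lem:H}
We have $\cM H=H$. If $z=0$, then $H$ is holomorphic on $\cN$.
\end{lemma}

\begin{proof}
Let $\omega=2\pi m/n$ with $\gcd(m,n)=1$ and $n$ odd.
No integer multiple of $\omega/2$ belongs to $\pi/2+\pi\Zset$,
and $j\omega\in\pi\Zset$ if and only if $n$ divides $j$.
Hence, the point $x_*+j\omega$ is exceptional only for $j\equiv0,1$,
and the point $x_*+j\omega+\omega/2+\pi/2$ is exceptional only for
$j\equiv0$, modulo $n$.

The identity $L_1[w]+L_2[z]=\mbox{constant}$ holds in the whole strip
$|\Im x|<\tau$.
After dividing it by $2ab\lambda$, we see that the terms with $\mu$ or $\nu$
that are not in $H_1$ are holomorphic at $x_*$,
and the terms with $F$ that are not in $H_2$ are meromorphic at $x_*$.
So $H(\cdot,\omega)$ is meromorphic at $x_*$, and holomorphic if $z=0$.

These values of $\omega$ accumulate at $\omega_1$.
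By the identity theorem, $\cM H-H$ vanishes for all $\omega$.
If $z=0$, so do the Laurent coefficients of $H$ of negative order in
$x-x_*(\omega)$.
\end{proof}

The map $(x,\omega)\mapsto(\varphi,\varphi_+)$ is a real analytic
diffeomorphism from a neighborhood of $\{\omega=0\}$ onto a neighborhood of the
diagonal.
The forms $\rmd\varphi$ and $\rmd\varphi_+$ are meromorphic on
$\Cset\times\{|\omega|<\omega_0\}$,
so the dual vector fields $\partial_\varphi$ and $\partial_{\varphi_+}$ are
meromorphic as well.
By~(\ref{eq:Midpoint}), $\psi$ is a function of $\varphi+\varphi_+$.
Following Abel's method for functional equations,
we eliminate the unknown functions by differentiation:
\[
\cD H_1=0,\qquad
\cD=\partial_\varphi\partial_{\varphi_+}(\partial_\varphi-\partial_{\varphi_+}).
\]

\begin{pro}\label{pro:Obstruction}
If $(w,z)$ is balanced, then $z=0$.
\end{pro}

\begin{proof}
Assume that $z\neq0$, so the residue $r$ in~(\ref{eq:Residue}) is nonzero.
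Formula~(\ref{eq:F}) expresses $H_2$ as a polynomial of degree two,
with meromorphic coefficients, in the seven quantities
\[
g(\varphi),\quad g(\varphi_+),\quad g(\psi),\quad
g(\varphi_-),\quad g(\varphi_{++}),\quad g(\psi_-),\quad g(\psi_+).
\]
The last four are holomorphic on $\cN$, because $\omega_1<\pi/4$.
By~(\ref{eq:Residue}), the monodromy adds to these quantities the vector
$2\pi\rmi r\,(1,1,-2,0,0,0,0)$.
Let $R(x,\omega)$ be the value of the quadratic part of the polynomial at
$(1,1,-2,0,0,0,0)$.
Then $R$ is meromorphic on $\Cset\times\{|\omega|<\omega_0\}$, and
\[
(\cM-1)^2H_2=2(2\pi\rmi r)^2R .
\]
The operator $\cD$ commutes with $\cM$,
and $\cD H_2=\cD H$ is single-valued by Lemma~\ref{lem:H}.
Therefore, $\cD R=0$ on $\cN$, and then everywhere.

Now we go back to the real domain.
The function $R$ is real analytic on a strip $0<\varphi_+-\varphi<c_0$.
The level sets of $\varphi$, $\varphi_+$, and $\varphi+\varphi_+$ in this strip
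are connected, so the equation $\cD R=0$ implies that
\[
R=R_1(\varphi)+R_2(\varphi_+)+R_3(\varphi+\varphi_+)
\]
for some continuous functions $R_1,R_2,R_3:\Rset\to\Rset$.
In particular, $R(0,\omega)$ is bounded as $\omega\to0^+$.

On the other hand, $2ab\lambda R$ is the sum of three
expressions~(\ref{eq:F}), in which each affine function is replaced by its
linear part and evaluated at real numbers.
For $\omega>0$ we have $\ell>0$ and $J>0$,
so the six terms of the form $d_\perp^2/2\ell$ or $p^2/2J$ are nonnegative.
The other terms are bounded.
In the expression that comes from $F_-$, the first endpoint of the chord is not
displaced and the second one is displaced by $D(\varphi)\gamma_0(\varphi)$.
There, $|d_\perp|$ is $D(\varphi)$ times the distance from the origin to the
line of the chord, which stays away from zero as $\omega\to0^+$.
Since $\ell\le C\lambda$, we conclude that
\[
2ab\lambda R\ge c_0/\lambda-C .
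\]
Thus, $R(0,\omega)\to+\infty$ as $\omega\to0^+$, which is a contradiction.
\end{proof}

\begin{pro}\label{pro:Kernel}
If $(w,0)$ is balanced, then $w\in\cK$.
\end{pro}

\begin{proof}
Replacing $x$ by $x+\omega/2+\pi/2$ in Proposition~\ref{pro:Potentials}(1),
we see that the hypothesis is invariant under the symmetry
\begin{equation}\label{eq:Symmetry}
(\mu,\nu)\mapsto(\nu(\cdot+\pi),\mu).
\end{equation}

First, we choose suitable coordinates on $\cN$.
Let $\zeta=(\varphi-\varphi_+)/2$ and $\chi=(\varphi+\varphi_+)/2$.
By Lemma~\ref{lem:Exceptional}, $\zeta$ has a simple zero at $x=x_*(\omega)$,
and $\chi-\varphi_*$ is even in $x-x_*(\omega)$ and vanishes there.
So $\sigma=(\chi-\varphi_*)/\zeta^2$ is holomorphic, and
\[
\sigma|_{x=x_*(\omega)}=\frac{\Phi_{xx}}{2\Phi_x^2}(x_*,\omega)
=\frac{-k^2\sin\varphi_*\cos\varphi_*}{2(1-k^2\sin^2\varphi_*)}
=\frac{-\rmi ab}{2\lambda^2}.
\]
This value has a nonzero derivative in $\omega$.
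Hence, $(\zeta,\sigma)$ are holomorphic coordinates on $\cN$ if $r_0$ is small.
In these coordinates,
\begin{gather*}
\varphi=\varphi_*+\sigma\zeta^2+\zeta,\qquad
\varphi_+=\varphi_*+\sigma\zeta^2-\zeta,\\
\partial_\varphi+\partial_{\varphi_+}=\zeta^{-2}\partial_\sigma,\qquad
\partial_\varphi-\partial_{\varphi_+}=
\partial_\zeta-2\sigma\zeta^{-1}\partial_\sigma .
\end{gather*}

Second, we study the zeros of $D$.
The function $H=H_1$ is holomorphic, so
\[
\mu''(\varphi)=\partial_\varphi(\partial_\varphi-\partial_{\varphi_+})H
\]
has at most a triple pole at $\zeta=0$.
Once $\sigma$ is fixed, $\varphi$ is a local coordinate. Thus,
\begin{equation}\label{eq:LocalMu}
\mu(\varphi)=\frac{r_{-1}}{\varphi-\varphi_*}
+\big(r_1+r_2(\varphi-\varphi_*)\big)\log(\varphi-\varphi_*)
+\mbox{holomorphic}
\end{equation}
near $\varphi_*$.
Here, $\mu$ is the principal branch on the plane cut along the vertical rays
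that go from the zeros of $D$ away from the real axis.
By~(\ref{eq:Symmetry}) and complex conjugation,
both $\mu$ and $\nu$ have this form at every zero of $D$.
Their second derivatives match on the two sides of each cut near its tip,
and then along the whole cut by Proposition~\ref{pro:Continuation}.
So $\mu''$ and $\nu''$ are $2\pi$-periodic meromorphic functions on $\Cset$.

Third, we study the behavior at infinity.
We deduce from~(\ref{eq:Midpoint}) and~(\ref{eq:LocalMu}) that
\[
\frac{D(\psi)}{ab}\,\nu'(\psi)=
\zeta^{-2}\partial_\sigma H-\mu'(\varphi)-\mu'(\varphi_+)=\Order(\zeta^{-2})
\]
when $\zeta\to0$ with bounded argument.
The function $\rme^{\rmi\psi}$ has a simple zero and $D(\psi)$ has a double
pole at $\zeta=0$.
Hence, this branch of $\nu'$ is bounded when $\Im\psi\to+\infty$ and $\Re\psi$
stays in any bounded interval.
By the Cauchy estimates, the periodic function $\nu''$ is a holomorphic
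function of $\rme^{\rmi\psi}$ at the origin.
It vanishes there, because $\nu'$ is bounded.
So this branch of $\nu'$ is also holomorphic in $\rme^{\rmi\psi}$ at the
origin, with some value $\nu'(\rmi\infty)$.
The identity $\cM H=H$ now reads
\[
4\pi\rmi\,(r_1+r_2\sigma\zeta^2)+2\pi\nu'(\rmi\infty)=0 .
\]
That is, $r_2=0$ and $r_1=\rmi\nu'(\rmi\infty)/2$.

Finally, we apply these conclusions to all the images of $(\mu,\nu)$ under the
iterates of~(\ref{eq:Symmetry}), and we use complex conjugation again.
We find that $\mu'$ and $\nu'$ are rational functions of $\rme^{\rmi\varphi}$,
finite at $\pm\rmi\infty$, with at most double poles at the zeros of $D$.
The residue of $\mu'$ at both $\varphi_*$ and $\varphi_*+\pi$ is
$r_1=\rmi\nu'(\rmi\infty)/2$,
and the residue of $\nu'$ at both points is $\rmi\mu'(\rmi\infty)/2$.
Since $\int_0^{2\pi}\mu'=0$, the residue theorem on a half-strip gives
$\mu'(\rmi\infty)=-2\rmi r_1$.
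Therefore, the four residues are equal to $r_1$, and
$\mu'(\rmi\infty)=\nu'(\rmi\infty)=-2\rmi r_1$.

Let $g=\alpha\log D+\beta\vartheta$, where $\alpha-\rmi\beta/2=r_1$.
By~(\ref{eq:Residue}), the derivatives of $\mu-g$ and $\nu-g$ have no residues
and vanish at $\pm\rmi\infty$.
So $\mu-g$ and $\nu-g$ are periodic, meromorphic, bounded at $\pm\rmi\infty$,
and have at most simple poles at the zeros of $D$.
Their products with $D$ are trigonometric polynomials of degree at most two.
This means that $w-(Dg,Dg)\in\cE$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Linear}]
We can take $\omega_0$ as small as we wish,
so Proposition~\ref{pro:Kernel} shows that the space in the statement is
contained in $\cK$.
It contains $\cZ$ by Proposition~\ref{pro:Logarithmic}.
Each element of $\cE$ is tangent to a smooth path of elliptic pairs,
which are integrable, so its first order potentials are constant by
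Proposition~\ref{pro:Potentials}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Main}]
Assume that there exists a sequence of nonelliptic $\rho_0$-integrable pairs
that tends to $(Q_0,|\cdot|)$ in the $C^{22}$-norm.
We normalize them as in Lemma~\ref{lem:Normalization},
and we omit the index of the sequence.
We obtain ellipses that tend to $Q_0$ and nonzero deformations
\[
w=z+w^\perp,\qquad z\in\cZ,\qquad w^\perp\in\cK^\perp,
\]
such that $\|w\|_{C^{22}}\to0$.
All norms on $\cZ$ are uniformly equivalent, so $\|w^\perp\|_{H^{22}}\to0$. Set
\[
\delta=\|w^\perp\|_{L^2}+\|z\|_{L^2}^2>0,\qquad n_*=\delta^{-1/22}\to+\infty .
\]
The Sobolev embedding and interpolation give
\[
\|w^\perp\|_{C^3}\le C\|w^\perp\|_{H^4}\le C\delta^{18/22}=Cn_*^4\delta,\qquad
\|w\|_{C^3}+\|z\|_{C^3}\le C\delta^{1/2}=Cn_*^{-11}.
\]
Thus, Proposition~\ref{pro:Potentials}(3) eventually applies to all resonances
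with $n\le n_*$.
Polarizing Proposition~\ref{pro:Potentials}(2), we also get
$|L_2[w]-L_2[z]|\le Cn_*^8\delta^{3/2}$ at those resonances.
Since $L_1[z]$ is constant, we conclude that
\begin{equation}\label{eq:AlmostBalanced}
\osc\big(L_1[w^\perp]+L_2[z]\big)\le Cn_*^{10}\delta^{3/2}=C\delta/n_*,
\qquad n\le n_* .
\end{equation}

Let $f$ be the function~(\ref{eq:f}) associated to $w^\perp$,
so $\|f\|_{L^2}\le C\delta$.
From~(\ref{eq:Rows}) and~(\ref{eq:AlmostBalanced}) we obtain that
$|\hat f(n)|\le C\delta/(1+|n|)$ for $|n|\le n_*$. Besides,
\[
\Big(\sum_{|n|>n_*}|\hat f(n)|^2\Big)^{1/2}
\le Cn_*^{-22}\|w^\perp\|_{H^{22}}={\rm o}(\delta).
\]
Hence, the sequence $f/\delta$ is relatively compact in $L^2$.
The changes of variables in~(\ref{eq:f}) converge smoothly,
so $w^\perp/\delta$ is relatively compact too.
Along a subsequence, $w^\perp/\delta\to w_\infty$ and
$z/\delta^{1/2}\to z_\infty$, where
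\[
w_\infty\in\cK^\perp,\qquad z_\infty\in\cZ,\qquad
\|w_\infty\|_{L^2}+\|z_\infty\|_{L^2}^2=1,
\]
and the spaces now refer to $Q_0$.
We fix a resonance, divide~(\ref{eq:AlmostBalanced}) by $\delta$,
and pass to the limit in $L^2$.
This shows that $(w_\infty,z_\infty)$ is balanced.
Then $z_\infty=0$ by Proposition~\ref{pro:Obstruction},
and $w_\infty\in\cK\cap\cK^\perp=\{0\}$ by Proposition~\ref{pro:Kernel}.
This contradicts the normalization.
\end{proof}

\end{document}
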